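\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Smooth kernels and Condition R]{Boundary smoothness of the Bergman kernel does not imply Condition R}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$ we construct a smoothly bounded pseudoconvex domain $\Omega\subset\C^n$ with two properties: (i) its Bergman kernel is smooth on $\Ob\times\Omega$ and satisfies Conditions A and B of Bell and Ligocka, and (ii) some function in $C^\infty(\Ob)$ has an unbounded Bergman projection. So Conditions A and B do not imply Condition R. On the same domain, all conjugate holomorphic functions in $L^2(\Omega)$ project into $C^\infty(\Ob)$.
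\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $\Omega\subset\C^n$ be a smoothly bounded domain, with Bergman projection $B$ and Bergman kernel $K$. This paper is concerned with the following question: if $K(\cdot,q)$ is smooth up to the boundary for each $q\in\Omega$, must $B$ preserve $C^\infty(\Ob)$?

Both properties come from the work of Bell and Ligocka \cite{BL} on biholomorphic maps. The first is their \emph{Condition A}, and the second is \emph{Condition R}. Their \emph{Condition B} requires that for each $p\in\Ob$ the vectors
\[
\Bigl(K(p,q),\frac{\partial K}{\partial p_1}(p,q),\dots,\frac{\partial K}{\partial p_n}(p,q)\Bigr),\qquad q\in\Omega,
\]
span $\C^{n+1}$. They proved that R implies A and B, and that biholomorphic maps between domains satisfying A and B extend smoothly to the closures. Bell and Boas \cite{BB81} then characterized Condition R as Condition A together with a growth restriction: every $C^l(\Ob)$ norm of $K(\cdot,q)$ is bounded by a negative power of the boundary distance of $q$. To our knowledge it has remained undecided whether this restriction is automatic. We show that it is not, even on pseudoconvex domains.

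\begin{theorem}\label{T:main}
For every $n\geq3$ there is a smoothly bounded pseudoconvex domain $\Omega\subset\C^n$ such that
\begin{itemize}
\item[(i)] $K\in C^\infty(\Ob\times\Omega)$;
\item[(ii)] the closed linear span of $\{K(\cdot,q):q\in\Omega\}$ in $C^\infty(\Ob)$ contains all holomorphic polynomials;
\item[(iii)] $Bf$ is unbounded for some $f\in C^\infty(\Ob)$.
\end{itemize}
\end{theorem}

Part (ii), applied to polynomials of degree at most one, gives Condition B. Thus:

\begin{corollary}\label{C:main}
On smoothly bounded pseudoconvex domains in $\C^n$, $n\geq3$, Conditions A and B together are strictly weaker than Condition R.
\end{corollary}

The construction needs a third variable, and we do not settle the case $n=2$.

The domain has the form
\begin{equation}\label{E:intro}
|w-e^{i\theta}|^2<1-\varphi(\theta,\zeta),\qquad \theta=\log|z|^2,\quad \zeta\in\C^{n-2}.
\end{equation}
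Its slice $\{\zeta=0\}$ is a worm domain \cite{DF1}, and its fibers over the worm are balls. As in \cite{Lig}, powers of the radius of these balls act as weights on the worm. We choose $\varphi$ so that, on approach to the boundary, these weights alternate between two shapes. The proof has one step for each shape.

For the first step, put $v=w-e^{i\theta}$ and expand a holomorphic function as $F=\sum F_\nu(z,\zeta)v^\nu$. For a sequence $\mu_\nu$ one has
\begin{equation}\label{E:dbarM}
\dbar\sum_\nu\mu_\nu F_\nu v^\nu=\sum_\nu(\nu+1)(\mu_\nu-\mu_{\nu+1})F_{\nu+1}v^\nu\;\dbar e^{i\theta}.
\end{equation}
On long ranges of frequencies $\nu$ the weights are narrow Gaussians in $\theta$. They then have the effect of Kohn's weights \cite{Kohn}: the $\dbar$-equation with right-hand side \eqref{E:dbarM} has a small solution even when $\mu_\nu$ grows like a high power of $\nu$. On the remaining ranges we keep $\mu_\nu$ constant. The outcome is a duality estimate for a sequence $\mu_\nu$ of superpolynomial but subexponential growth. This suffices to treat compactly supported data, hence the kernel.

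The second step concerns the remaining ranges. There one of the weights has the form $\rho(\theta)(1-|v|^2)^a$, where $\rho$ is a mollified indicator function of $[-\pi,\pi]$. The Fourier transform of $\rho$ vanishes at the nonzero integers. As a result, a negative power of $w$, suitably cut off, is very nearly the projection of a function with much smaller derivatives. This forces $B$ to lose more derivatives on each successive range.

Herbig, McNeal, and Straube \cite{HMS} found another consequence of Condition R, namely that $B$ smooths conjugate holomorphic functions. Our second result shows that this consequence does not imply Condition R either.

\begin{theorem}\label{T:conj}
On the domain constructed for Theorem \ref{T:main}, $Bf\in C^\infty(\Ob)$ for every conjugate holomorphic $f\in L^2(\Omega)$.
\end{theorem}

The first smooth domain without Condition R, due to Barrett \cite{Ba84}, is not pseudoconvex, and on it the projection is already irregular for compactly supported data. Kiselman \cite{Ki} and Barrett \cite{Ba92} traced irregularity on worm domains to singular powers of $w$ that arise from zeros of a Fourier transform. We use this mechanism in the second step. Christ \cite{Ch} proved that smooth worms fail Condition R, by an argument that does not decide whether they satisfy Condition A. See \cite{BS} for a survey. Related to our first step is the recent example of Wang, Yuan, and Zhang \cite{WYZ}, which shows that in $\C^3$ a boundary disc need not obstruct compactness of the $\dbar$-Neumann operator.

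Section \ref{S:domain} contains the definition of $\Omega$ and a criterion for smoothness of holomorphic functions on it. In Section \ref{S:proof} we formulate the two steps as Propositions \ref{P:duality} and \ref{P:loss}, and deduce Theorem \ref{T:main}. These propositions are proved in Sections \ref{S:duality} and \ref{S:loss}, and Theorem \ref{T:conj} in Section \ref{S:conj}.

\section{The domain and its circle actions}\label{S:domain}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and $A^2(\Omega)$ for the Bergman space. Let $d=n-2$. Points of $\C^n$ are $(z,\zeta,w)\in\C\times\C^d\times\C$, and
\[
\theta=\log|z|^2,\qquad v=w-e^{i\theta},\qquad \sigma=1-|v|^2=2\re(we^{-i\theta})-|w|^2 .
\]
Note that $\sigma\le 2|w|$. Put $\beta=\pi+1$ and $U=\{(z,\zeta):|\theta|<\pi+3,\ |\zeta|<3\}$.

The complex Hessian of a real function $f$ is denoted by $\Hs f$. Both $\Hs f$ and $|\partial f|^2$ are regarded as Hermitian forms, and $\omega=|\partial\theta|^2$. Let $\theta^*$ be a local branch of $2\arg z$. Then $\theta+i\theta^*$ is holomorphic, $\partial\theta^*=-i\partial\theta$, and the form
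\[
\Ls f=e^{-\theta^*}\Hs(e^{\theta^*}f)=\Hs f+2\re\bigl(\partial f\,\overline{\partial\theta^*}\bigr)+f\omega
\]
does not depend on the branch.

Fix a smooth nondecreasing function $\kappa$ that is $0$ on $(-\infty,0]$, positive on $(0,\infty)$, and $1$ on $[1,\infty)$. Let $\chi(x)=\int_0^xe^t\kappa(t)\,dt$, so that $0\le\chi\le\chi'\le\chi''$. For $k\geq1$ set
\[
a_k=84nk+1,\qquad m_k=41a_k,\qquad N_k=4(k+1)m_{k+1},\qquad L_k=4^kN_k^2,
\]
and let $L_0=2$, $T_0=1$. The only free parameters are integers $T_1,T_2,\dots$. For $k\ge1$ we put $\eta_k=T_k^{-m_k}$ and $\Lambda_k=\eta_k^{-2}$, and we require
\begin{equation}\label{E:growth}
T_k\geq e^{L_k},\qquad T_{k+1}\geq\Lambda_k^2 .
\end{equation}
Finitely many further lower bounds will be imposed on each $T_k$. They depend only on $n$, $k$, and $T_{k-1}$, so they can all be met by induction. In this section and in Section \ref{S:loss}, constants implied by $\lesssim$ also depend only on $n$, $k$, and $T_{k-1}$. The index $k$ is often dropped when it is fixed.

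For $k\geq1$ let
\[
\rho_k(\theta)=\sqrt{\lambda/\pi}\int_{-\pi}^{\pi}e^{-\lambda(\theta-x)^2}\,dx,\qquad \lambda=a_k\log T_k .
\]
As a convolution of even log-concave functions, $\rho=\rho_k$ is even and log-concave, hence nonincreasing in $|\theta|$. Also $0<\rho\le1$, and $\rho\ge1/2$ on $[-1,1]$. The Fourier transform of $\rho$ vanishes at the nonzero integers, and $\rho(\theta)\le e^{-\lambda(|\theta|-\pi)^2}$ for $|\theta|\geq\pi$. Therefore
\begin{equation}\label{E:rho}
\rho(\theta)\le T^{-a}\quad(|\theta|\geq\beta),\qquad
\Bigl|\int_{-\beta}^{\beta}\rho(\theta)e^{-il\theta}d\theta\Bigr|\le T^{-a}\quad(l=1,2,\dots).
\end{equation}
For $|\theta|\le\pi+3$ we have $\rho\geq T^{-16a}$ and $|\rho^{(i)}|\le C_i\lambda^i\rho$. Hence, on this interval,
\begin{equation}\label{E:rhoder}
\|T^{-20}\rho^{-1/a}\|_{C^{k+2}}\lesssim T^{-3}.
\end{equation}

On $U$ define $u_k=\log(T_k|\zeta|^2)+L_k\theta^2$ for $k\geq0$, and
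\begin{align*}
\varphi_0&=\chi(|\theta|-\beta)+\chi(u_0),\\
\varphi_k&=\kappa(u_k-1)X_k+\eta_k\chi(u_k),\qquad
X_k=T_k^{-20}|\zeta|^{2m_k}\rho_k(\theta)^{-1/a_k},\qquad k\geq1.
\end{align*}
The $\varphi_k$ are smooth and nonnegative. For $k\ge1$, $\varphi_k$ vanishes where $u_k\le0$. Moreover $u_0\le u_1\le\cdots$.

\begin{lemma}\label{L:phi}
We have $\Ls\varphi_0\geq\varphi_0\,\omega$. If $k\ge1$ and $T_k$ is large enough, then
\begin{itemize}
\item[(i)] $\|\varphi_k\|_{C^k(U)}\le1/T_k$, and $|\varphi_k-X_k|\le\frac12T_k^{-40a_k}$ on $U$;
\item[(ii)] $\Ls\varphi_k\geq0$, and $\Ls\varphi_k\geq\eta_k(|\partial u_k|^2+\Hs u_k)$ where $u_k\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u=u_k$ with $k\geq0$. Since $\Hs u\geq2L_k\omega\geq4\omega$ and $\chi''\geq\chi'$,
\begin{equation}\label{E:chi}
\Ls\chi(u)\geq\chi'(u)\bigl(|\partial u|^2+\Hs u-2|\partial u|\,\omega^{1/2}\bigr)\geq\tfrac12\chi'(u)\bigl(|\partial u|^2+\Hs u\bigr).
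\end{equation}
Together with $\Ls\chi(|\theta|-\beta)=(\chi''+\chi)\omega$, this proves the claim about $\varphi_0$.

Let $k\geq1$. We can write $X=\eta e^{mu}Y(\theta)$, where $\|Y\|_{C^{k+2}}\lesssim T^{-3}$ by \eqref{E:rhoder}. On $\{0\le u\le2\}$, derivatives of $u$ of order $i\le k$ are $\lesssim T^{i/2}$. On $\{u\geq2\}$, $\varphi_k$ equals $X+\eta T|\zeta|^2e^{L\theta^2}$ plus a fixed multiple of $\eta$. Hence $\|\varphi_k\|_{C^k}\lesssim T^{-3}+\eta T^{1+k/2}$ and $|\varphi_k-X|\lesssim\eta T$. This gives (i).

The logarithm of $e^{\theta^*}X$ is plurisubharmonic, so $\Ls X\geq0$. On $\{1\le u\le2\}$ the formula $X=\eta e^{mu}Y$ gives
\[
\bigl|\Ls(\kappa(u-1)X)\bigr|\lesssim\eta T^{-3}\bigl(|\partial u|^2+\Hs u\bigr).
\]
Since $\frac12\chi'\geq e/2>1$ on $[1,\infty)$, (ii) follows from \eqref{E:chi}.
\end{proof}

Now set
\[
\varphi=\sum_{k\geq0}\varphi_k,\qquad\delta=\sigma-\varphi,\qquad\Omega=\{(z,\zeta,w)\in U\times\C:\delta>0\}.
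\]
By Lemma \ref{L:phi} and \eqref{E:growth}, $\varphi$ is smooth, and
\begin{equation}\label{E:tail}
\sum_{i>k}\varphi_i\le 2/T_{k+1}\le1/4,\qquad k\geq0.
\end{equation}
The $C^1$ norm of $\varphi$ is bounded independently of the $T_k$. So the distance to $b\Omega$ is at least $c\,\delta$, with $c>0$ independent of the $T_k$. We shall use the vector fields
\[
V_1=z\frac{\partial}{\partial z},\qquad V_2=\sum_i\zeta_i\frac{\partial}{\partial\zeta_i},\qquad V_3=v\frac{\partial}{\partial w}.
\]

\begin{lemma}\label{L:domain}
$\Omega$ is a smoothly bounded pseudoconvex domain. At every boundary point, $V_i\delta\neq0$ for some $i$.
\end{lemma}

\begin{proof}
Since $\varphi_0>1$ near $bU$, $\Omega$ is relatively compact in $U\times\C$. The function $\tilde\varphi=\varphi-\chi(|\theta|-\beta)$ is nonnegative and nondecreasing in $|\zeta|$, and $V_2\tilde\varphi>0$ wherever $\tilde\varphi>0$. Shrinking first $v$ and then $\zeta$ retracts $\Omega$ to an annulus, so $\Omega$ is connected.

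Consider a boundary point. If $v\ne0$, then $V_3\delta=-|v|^2\neq0$. If $v=0$, then $\varphi=1$ and $d\delta=-d\varphi$. In that case either $\tilde\varphi>0$, and $V_2\delta\neq0$; or $\tilde\varphi$ and $d\tilde\varphi$ vanish, $\chi(|\theta|-\beta)=1$, and $V_1\delta\ne0$.

Finally, $-e^{\theta^*}\delta=e^{\theta^*}|w|^2-2\re(we^{-i(\theta+i\theta^*)})+e^{\theta^*}\varphi$, so that
\begin{equation}\label{E:levi}
\Hs(-e^{\theta^*}\delta)\geq e^{\theta^*}\Ls\varphi\geq0.
\end{equation}
Thus $\Omega$ has plurisubharmonic local defining functions.
\end{proof}

Rotation of $z$, of $\zeta$, or of $v$ preserves $\delta$ and the volume element. The first two actions are holomorphic, so they commute with $B$. The third is not holomorphic. Let $E_\nu$, $\nu\in\mathbb Z$, be its Fourier projections on $L^2(\Omega)$. For $F\in A^2(\Omega)$ we have $E_\nu F=0$ when $\nu<0$, and
\[
E_\nu F=F_\nu v^\nu,\qquad F_\nu(z,\zeta)=\frac1{\nu!}\frac{\partial^\nu F}{\partial w^\nu}(z,\zeta,e^{i\theta}),\qquad\nu\geq0.
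\]
The coefficient $F_\nu$ is holomorphic in $\zeta$, and the chain rule gives
\begin{equation}\label{E:rec}
\dbar F_\nu=(\nu+1)F_{\nu+1}\,\dbar e^{i\theta}.
\end{equation}
Also $\|V_3^sF\|^2=\sum\nu^{2s}\|E_\nu F\|^2$. The next lemma is an instance of the standard fact that transversal derivatives control holomorphic functions.

\begin{lemma}\label{L:smooth}
If $F$ is holomorphic and $V_i^sF\in L^2(\Omega)$ for all $i$ and all $s\ge0$, then $F\in C^\infty(\Ob)$. Each $C^l(\Ob)$ norm of $F$ is controlled by finitely many of the norms $\|V_i^sF\|$.
\end{lemma}

\begin{proof}
The operator $v^s\partial_w^s$ is a polynomial in $V_3$. By Lemma \ref{L:domain}, near each boundary point one of the holomorphic fields $V=V_1,V_2,\partial_w$ satisfies $V\delta\neq0$ and $V^sF\in L^2$ for all $s$. Use holomorphic coordinates in which $V$ is a coordinate field. Cauchy's estimates give $\partial^\alpha V^sF=O(\delta^{-n-|\alpha|})$. Take $s=n+|\alpha|+1$, and integrate $s$ times along inward segments in the complex lines tangent to $V$. This bounds $\partial^\alpha F$.
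\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

For a positive sequence $\mu=(\mu_\nu)_{\nu\geq0}$ and $F\in A^2(\Omega)$, let
\[
\|F\|_\mu^2=\sum_\nu\mu_\nu^2\|E_\nu F\|^2 .
\]
The first proposition is a duality estimate of the kind that holds in Sobolev norms when $B$ is regular; compare \cite{BB84} and \cite[Section 2]{HMS}.

\begin{proposition}\label{P:duality}
There is a nondecreasing sequence $\mu$ with $\mu_0=1$, with $\mu_\nu\le\nu^{\log\nu}$ for $\nu\geq1$, and with $\nu^s=O(\mu_\nu)$ for every $s$, such that for all $F\in A^2(\Omega)$
\begin{equation}\label{E:duality}
\|F\|_\mu\le2\sup\bigl\{|(F,H)|:H\in A^2(\Omega),\ \|H\|_{1/\mu}\le1\bigr\}.
\end{equation}
\end{proposition}

Finiteness of $\|F\|_\mu$ is not assumed here. Note that $\|F\|_\mu$ controls $\|V_3^sF\|$ for every $s$.

\begin{proposition}\label{P:loss}
For each $k\geq2n$ there is a constant $C_k$, depending only on $n$, $k$, and $T_{k-1}$, with the following property. If
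\begin{equation}\label{E:assume}
\sup_\Omega|Bf|\le\Gamma\|f\|_{C^{k-2n}(\Ob)}\qquad\text{for all }f\in C^\infty(\Ob),
\end{equation}
then $T_k\le C_k(1+\Gamma)$.
\end{proposition}

Our last requirement on the parameters is that $T_k\geq kC_k$ for $k\geq2n$. We postpone the proofs of the two propositions.

\begin{proof}[Proof of Theorem \ref{T:main}]
(i) Let $f\in C_0^\infty(\Omega)$ be supported in $\{\delta\geq t\}$, where $0<t<1$. Integration over the discs $|v|^2<1-\varphi$ shows that
\begin{equation}\label{E:inner}
\int_{\{\delta\geq t\}}|E_\nu H|^2\le(1-t)^{\nu+1}\|E_\nu H\|^2,\qquad H\in A^2(\Omega).
\end{equation}
Therefore
\[
|(Bf,H)|=|(f,H)|\le\|f\|\,\|H\|_{1/\mu}\,\sup_\nu\mu_\nu(1-t)^{\nu/2}.
\]
The supremum is finite, so \eqref{E:duality} gives $\|Bf\|_\mu\le C_t\|f\|$. The generators of the rotations of $z$ and $\zeta$ commute with $B$, and they act on holomorphic functions as $iV_1$ and $iV_2$. Hence $\|V_1^sBf\|$ and $\|V_2^sBf\|$ are controlled by $\|f\|_{C^s}$. By Lemma \ref{L:smooth}, $B$ maps $C_0^\infty(\Omega)$ continuously to $C^\infty(\Ob)$.

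As in \cite{Ke}, $K(\cdot,q)=Bf_q$, where $f_q\in C_0^\infty(\Omega)$ is radial about $q$ and has integral one. Locally in $q$ the $f_q$ can be taken to be translates of one function. This proves (i).

(ii) Let $P$ be a monomial, of degree $l$ in $w$, and let $f_t=\kappa(\delta/t-1)P\in C_0^\infty(\Omega)$. Only the projections $E_0,\dots,E_l$ of $P-f_t$ can be nonzero. Thus
\[
|(P-Bf_t,H)|=|(P-f_t,H)|\le\mu_l\|P-f_t\|\,\|H\|_{1/\mu},
\]
and $\|P-Bf_t\|_\mu\to0$ as $t\to0$. The functions $P-Bf_t$ are eigenfunctions of $V_1$ and $V_2$, with eigenvalues independent of $t$. So $Bf_t\to P$ in $C^\infty(\Ob)$, by Lemma \ref{L:smooth}. By (i), the Riemann sums for $Bf_t=\int K(\cdot,q)f_t(q)\,dV(q)$ also converge in $C^\infty(\Ob)$.

(iii) Suppose that $B$ maps $C^\infty(\Ob)$ to $L^\infty(\Omega)$. By the closed graph theorem, \eqref{E:assume} holds for all large $k$ with a single $\Gamma$. Then $kC_k\le T_k\le C_k(1+\Gamma)$ for all large $k$, which is impossible.
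\end{proof}

\section{Duality with superpolynomial weights}\label{S:duality}

In this section the constants $C$, $C'$, $c$, and $c_0$ are independent of $k$ and $\nu$.

\subsection{A $\dbar$-estimate}

We use the Donnelly--Fefferman estimate \cite{DoF}, in the form for nonsmooth weights given in \cite{Bl}. Let $\Psi$ be a function on a pseudoconvex domain such that $-e^{-\Psi}$ is plurisubharmonic. Let $\alpha$ be a smooth $\dbar$-closed $(0,1)$-form with $i\bar\alpha\wedge\alpha\le h\,i\partial\dbar\Psi$, where $h\geq0$ is a locally bounded Borel function. Then $\dbar u=\alpha$ has a solution with $\int|u|^2\le C\int h$, where $C$ is absolute.

Our weight combines a Diederich--Forn\ae ss exhaustion \cite{DF2} with bounded plurisubharmonic functions whose Hessians are large, as in \cite{Ca}. Here they need to be large in one direction only.

\begin{lemma}\label{L:dbar}
There is $c_0>0$ with the following property. Let
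\[
\Theta=1+\frac{\varphi_0}{\delta}+\sum_{k\geq1}2^{-k}L_k\min(1,e^{u_k/2})\,\mathbf 1_{\{\delta<c_0\eta_k\}} .
\]
If $f\in L^2(\Omega)\cap C^\infty(\Omega)$ and $\dbar f=S\,\dbar\theta$ for a function $S$, then
\[
\|f-Bf\|^2\le C\int_\Omega|S|^2\,\Theta^{-1}.
\]
\end{lemma}

\begin{proof}
Since $f-Bf$ is the solution of least norm, it suffices to find $\Psi$ with $-e^{-\Psi}$ plurisubharmonic and $\Hs\Psi\geq c\,\Theta\omega$.

Let $\ell=-\log\delta$. By \eqref{E:levi},
\[
\Hs\ell\geq\delta^{-1}\Ls\varphi+|\partial\ell-\partial\theta^*|^2\geq\delta^{-1}\Ls\varphi+\tfrac12|\partial\ell|^2-\omega .
\]
Put $\Psi_0=\gamma(\ell+\theta^2)$ with $\gamma=1/400$. Because $|\theta|<7$,
\[
\Hs\Psi_0\geq\gamma\bigl(\delta^{-1}\Ls\varphi+\tfrac12|\partial\ell|^2+\omega\bigr),\qquad
|\partial\Psi_0|^2\le\gamma\bigl(\tfrac12|\partial\ell|^2+\omega\bigr),
\]
and $\frac12\delta^\gamma\le e^{-\Psi_0}\le\delta^\gamma$. It follows that
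\begin{equation}\label{E:Psi0}
\Hs\Psi_0\geq\gamma(1+\varphi_0/\delta)\,\omega,\qquad\Hs(-e^{-\Psi_0})\geq\tfrac\gamma2\,\delta^{\gamma-1}\Ls\varphi .
\end{equation}

Fix a smooth nondecreasing function $g\le3$ that equals $e^{x/2}$ for $x\le1$ and is constant for $x\geq2$. Choose $C'\geq12$ with $C'\gamma/2\geq1+\sup|g''|$. For $k\geq1$ let
\[
Q_k=g(u_k)-C'\eta_k^{-\gamma}e^{-\Psi_0}.
\]
On $\{\delta<\eta_k\}$, \eqref{E:Psi0} gives $\Hs Q_k\geq\Hs g(u_k)+\frac12C'\gamma\,\eta_k^{-1}\Ls\varphi_k$. Where $u_k\geq1$, this is at least $\Hs u_k$, by Lemma \ref{L:phi}(ii). Where $u_k\le1$, it is at least $\frac12e^{u_k/2}\Hs u_k$. Hence
\begin{equation}\label{E:Qk}
\Hs Q_k\geq L_k\min(1,e^{u_k/2})\,\omega\qquad\text{on }\{\delta<\eta_k\}.
\end{equation}
As $Q_k$ is continuous, this holds across $\{\zeta=0\}$ in the sense of currents.

We have $Q_k\le-3$ on $\{\delta\geq\eta_k\}$. So $\lambda_k=\max(Q_k,-1)$ is plurisubharmonic on $\Omega$, and $-1\le\lambda_k\le3$. Define $c_0$ by $C'c_0^\gamma=1/2$. Then $\lambda_k=Q_k$ on $\{\delta<c_0\eta_k\}$. The plurisubharmonic function $\Psi_k=-\log(4-\lambda_k)$ satisfies $\Hs\Psi_k\geq\frac15\Hs Q_k$ on that set.

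Let $\Psi=\sum_{k\geq0}2^{-k-1}\Psi_k$. Each $e^{-\Psi_k}$ is positive and plurisuperharmonic. Hence so is their weighted geometric mean $e^{-\Psi}$. The lower bound for $\Hs\Psi$ follows from \eqref{E:Psi0} and \eqref{E:Qk}.
\end{proof}

\subsection{Localization in frequency}

\begin{lemma}\label{L:freq}
If $F\in A^2(\Omega)$, $k\ge1$, and $\Lambda_k\le\nu<T_{k+1}$, then
\[
\int_\Omega|F_{\nu+1}v^\nu|^2\,\Theta^{-1}\le C\,2^kL_k^{-1}\|E_{\nu+1}F\|^2 .
\]
\end{lemma}

\begin{proof}
Let $R^2=1-\varphi$, so that $\delta=R^2-|v|^2$, and let
\[
I=\|E_{\nu+1}F\|^2=\frac{\pi}{\nu+2}\int_{\{\varphi<1\}}|F_{\nu+1}|^2R^{2\nu+4}\,dV(z,\zeta).
\]
Where $\varphi_0\geq1/4$ we use $\Theta^{-1}\le4\delta$. Since
\[
\int_{|v|<R}|v|^{2\nu}\delta\,dA=\frac{\pi R^{2\nu+4}}{(\nu+1)(\nu+2)},
\]
this region contributes at most $4I/(\nu+1)\le4I/L_k$.

Where $\varphi_0<1/4$ we have $R^2\geq1/2$, by \eqref{E:tail}. Therefore
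\[
\int_{|v|<R}|v|^{2\nu}dA\le4\pi R^{2\nu+4}/(\nu+2).
\]
As in \eqref{E:inner}, the part of this region with $\delta\geq c_0\eta_k$ contributes at most $4e^{-c_0\nu\eta_k}I$. This is at most $CI/L_k$, because $\nu\eta_k\geq\eta_k^{-1}\geq L_k$. On the remaining part, $\Theta^{-1}\le2^kL_k^{-1}\max(1,e^{-u_k/2})$.

It is now enough to prove, for each fixed $z$ with $\chi(|\theta|-\beta)<1/4$, that
\begin{equation}\label{E:ball}
\int_{\{u_k<0\}}|F_{\nu+1}|^2R^{2\nu+4}e^{-u_k/2}\,dV(\zeta)\le C\int_{\{u_k<0\}}|F_{\nu+1}|^2R^{2\nu+4}\,dV(\zeta).
\end{equation}
The set $\{u_k<0\}$ is a ball $|\zeta|<r$, on which $e^{-u_k/2}=r/|\zeta|$ and
\[
R^2=1-\chi(|\theta|-\beta)-\sum_{i>k}\varphi_i .
\]
By \eqref{E:tail}, and since $\nu<T_{k+1}$, the function $R^{2\nu+4}$ varies on this ball by at most a fixed factor. The spherical means of $|F_{\nu+1}|^2$ increase with $|\zeta|$. The function $r/|\zeta|$ decreases, and its mean over the ball is $2d/(2d-1)\le2$. So \eqref{E:ball} follows from Chebyshev's integral inequality.
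\end{proof}

\subsection{Proof of Proposition \ref{P:duality}}

\begin{lemma}\label{L:hilbert}
Let $M$ be a bounded, positive, invertible operator on $L^2(\Omega)$. Suppose that, for both signs,
\begin{equation}\label{E:gap}
\|M^{\pm1}F-BM^{\pm1}F\|\le\tfrac12\|M^{\pm1}F\|\qquad\text{for all }F\in A^2(\Omega).
\end{equation}
Then $\|MF\|\le2\sup\{|(F,H)|:H\in A^2(\Omega),\ \|M^{-1}H\|\le1\}$ for all $F\in A^2(\Omega)$.
\end{lemma}

\begin{proof}
Let $F\neq0$. The restriction of $BM^{-1}$ to $A^2(\Omega)$ is positive and bounded below, hence invertible. So there is $H\in A^2(\Omega)$ such that $x=MF$ and $y=M^{-1}H$ satisfy $Bx=By$. By \eqref{E:gap}, $Bx\neq0$, and
\[
|(F,H)|=|(x,y)|\geq\|Bx\|\|By\|-\|x-Bx\|\|y-By\|\geq\bigl(\tfrac34-\tfrac14\bigr)\|x\|\|y\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:duality}]
Let $k_0$ be a large integer, to be fixed below. Define $\mu_0=1$ and
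\[
\frac{\mu_{\nu+1}}{\mu_\nu}=
\begin{cases}(1+1/\nu)^{N_k}&\text{if }\Lambda_k\le\nu<T_{k+1}\text{ for some }k\geq k_0,\\ 1&\text{otherwise.}\end{cases}
\]
For $k\geq k_0$, \eqref{E:growth} and the definition of $N_k$ give
\[
\mu_{T_{k+1}}\geq(T_{k+1}/\Lambda_k)^{N_k}\geq T_{k+1}^{N_k/2}=\Lambda_{k+1}^{k+1}.
\]
Hence, if $k>k_0$ and $\Lambda_k\le\nu\le\Lambda_{k+1}$, then $\nu^k\le\mu_\nu\le\nu^{N_k}\le\nu^{\log\nu}$. The upper bounds also hold for $k=k_0$, and $\mu_\nu=1$ for $\nu\le\Lambda_{k_0}$. So $\mu$ has the required growth.

For an integer $t\ge0$, let $M_t$ multiply the range of $E_\nu$ by $\min(\mu_\nu,\mu_t)$ if $\nu\geq0$, and by $1$ if $\nu<0$. Denote by $\tilde\mu_\nu$ the multipliers of $M_t^{\pm1}$, for either sign. They are eventually constant. So \eqref{E:rec} yields, for $F\in A^2(\Omega)$, a formula with finitely many terms:
\[
\dbar M_t^{\pm1}F=ie^{i\theta}\sum_{\nu\ge0}(\nu+1)(\tilde\mu_\nu-\tilde\mu_{\nu+1})F_{\nu+1}v^\nu\;\dbar\theta .
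\]
A term can be nonzero only if $\Lambda_k\le\nu<T_{k+1}$ for some $k\geq k_0$. In that case $\nu\geq N_k$, and
\[
(\nu+1)|\tilde\mu_\nu-\tilde\mu_{\nu+1}|\le4N_k\tilde\mu_{\nu+1}.
\]
The terms are orthogonal with respect to the weight $\Theta^{-1}$, which is invariant under rotation of $v$. Lemmas \ref{L:dbar} and \ref{L:freq} now give
\[
\|M_t^{\pm1}F-BM_t^{\pm1}F\|^2\le C\sup_{k\geq k_0}\frac{2^kN_k^2}{L_k}\,\|M_t^{\pm1}F\|^2=C2^{-k_0}\|M_t^{\pm1}F\|^2 .
\]
Fix $k_0$ with $C2^{-k_0}\le1/4$. Then Lemma \ref{L:hilbert} applies to every $M_t$. Since $\|H\|_{1/\mu}\le\|M_t^{-1}H\|$, it bounds $\|M_tF\|$ by the right-hand side of \eqref{E:duality}. Let $t\to\infty$.
\end{proof}

\section{Loss of derivatives}\label{S:loss}

\subsection{Reduction to the worm}

Fix $k\geq2n$ and assume \eqref{E:assume}. We may suppose that $T=T_k$ exceeds any given constant depending on $n$, $k$, and $T_{k-1}$, since otherwise there is nothing to prove. Put
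\begin{gather*}
b=\frac{a+1}2,\qquad j=am-d,\qquad s=T_{k-1}^{-1}e^{-L_{k-1}\beta^2},\\
\varepsilon_1=\tfrac18s^mT^{-20},\qquad\varepsilon_2=T^{-3a},\qquad\varepsilon_3=T^{-13a},\qquad\tau=T^{-40a}.
\end{gather*}
Here $b$ and $j$ are positive integers. The terms $\varphi_0,\dots,\varphi_{k-1}$ vanish when $|\theta|\le\beta$ and $|\zeta|^2\le s$. So Lemma \ref{L:phi}(i), \eqref{E:growth}, and \eqref{E:tail} give
\begin{equation}\label{E:window}
\varphi\geq X-\tau\ \text{ on }U,\qquad\varphi\le X+\tau\ \text{ if }|\theta|\le\beta,\ |\zeta|^2\le s.
\end{equation}

Consider holomorphic functions that transform like $z^{-1}\zeta_1^j$ under separate rotations of $z,\zeta_1,\dots,\zeta_d$. They have the form
\begin{equation}\label{E:mode}
H=T^{-10a}z^{-1}\zeta_1^j\,h(\theta,w),
\end{equation}
where $h$ is holomorphic in $w$ and locally independent of $\theta$. Let $D_\theta=\{|w-e^{i\theta}|<1\}$. If $|\theta|\le\beta$, then $h(\theta,\cdot)$ is defined on all of $D_\theta$. Integration in $\zeta$ and $\arg z$ gives
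\begin{equation}\label{E:norm}
\|H\|^2=c_{j,d}\int_{-\pi-3}^{\pi+3}\int_{D_\theta}|h|^2\,W(\theta,\sigma)\,dA(w)\,d\theta,
\end{equation}
where
\[
W(\theta,t)=T^{-20a}\sup\{|\zeta|^{2am}:\varphi(\theta,\zeta)<t\},\qquad\sup\emptyset=0 .
\]
Observe that $T^{-20a}|\zeta|^{2am}=X^a\rho$. So \eqref{E:window} implies
\begin{equation}\label{E:W}
\begin{aligned}
W(\theta,t)&\le(t+\tau)^a\rho(\theta)&&\text{for all }\theta\text{ and all }t>0,\\
W(\theta,t)&\geq(t-\tau)^a\rho(\theta)&&\text{if }|\theta|\le\beta,\ \tau\le t\le8\varepsilon_1.
\end{aligned}
\end{equation}

For $|\theta|\le\beta$ and $\varepsilon_2\le r\le2\varepsilon_1$, let $q(r,\theta)$ be the point with $z=e^{\theta/2}$, $w=re^{i\theta}$, and $\zeta=(\zeta_1,0,\dots,0)$, where $\zeta_1>0$ is determined by $X=r/2$. At this point $|\zeta|^2\le s\le1$ and $\sigma\geq r$. Therefore
\begin{equation}\label{E:q}
\delta\geq r/4\quad\text{and}\quad|T^{-10a}z^{-1}\zeta_1^j|\gtrsim r^{a/2}\rho(\theta)^{1/2}\qquad\text{at }q(r,\theta).
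\end{equation}
Let $p=q(T^{-42k},0)$. From now on, $H$ denotes the orthogonal projection of $K(\cdot,p)$ onto the functions \eqref{E:mode}. It is obtained by averaging over the rotations against a character. We have
\begin{equation}\label{E:Hnorm}
\|H\|\le K(p,p)^{1/2}\lesssim\delta(p)^{-n}\lesssim T^{42nk}\le T^{a/2}.
\end{equation}
Write $h^\flat(r,\theta)=h(\theta,re^{i\theta})$. This is a holomorphic function of $\log r+i\theta$.

\begin{lemma}\label{L:point}
For $|\theta|\le\beta$ and $\varepsilon_2\le r\le2\varepsilon_1$,
\[
\rho(\theta)^{1/2}\,r^{b+1}|h^\flat(r,\theta)|\lesssim\min\bigl(r^{1/2}\|H\|,\ \Gamma r^{-k}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\theta'$ range over the interval of length $1/10$ that starts at $\theta$ and runs toward $0$ (either direction if $\theta=0$). There $\rho(\theta')\geq\rho(\theta)/2$. If $|w-re^{i\theta}|<r/10$, then $r\le\sigma(\theta',w)\le3r$ and $h(\theta',w)=h(\theta,w)$. The mean value inequality on this disc, \eqref{E:norm}, and \eqref{E:W} give $\rho(\theta)r^{a+2}|h^\flat|^2\lesssim\|H\|^2$. Since $2b=a+1$, this is the first bound.

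Next apply \eqref{E:assume} to a radial bump $f_q$ of radius $c\,\delta(q)$. This gives $|K(q,p)|=|Bf_q(p)|\lesssim\Gamma\delta(q)^{-k}$ for all $q\in\Omega$. Averaging, $|H|\lesssim\Gamma\delta^{-k}$. The second bound now follows from \eqref{E:q}.
\end{proof}

\subsection{A cancellation}

\begin{lemma}\label{L:ray}
If $\psi\in C_0^\infty((0,1))$ and $F$ is holomorphic on $D_\theta$, then
\[
\int_{D_\theta}\bar w^{-b}F(w)\psi(\sigma)\,dA=\frac{\pi e^{ib\theta}}{(b-1)!}\int_0^1\psi^{(b-1)}(r)(1-r)^{b-1}F(re^{i\theta})\,dr .
\]
\end{lemma}

\begin{proof}
After a rotation, $\theta=0$. It suffices to take $F=v^\nu$. Expanding $(1+\bar v)^{-b}$ shows that the left-hand side is
\[
\pi(-1)^\nu\frac{(\nu+b-1)!}{(b-1)!\,\nu!}\int_0^1(1-t)^\nu\psi(t)\,dt .
\]
Integrating by parts $b-1$ times gives the same value on the right.
\end{proof}

We apply this with
\[
\psi(t)=t^a\bigl(\kappa(t/\varepsilon_2-1)-\kappa(t/\varepsilon_1-1)\bigr),
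\]
and set
\[
J=\int_{-\beta}^{\beta}\rho(\theta)\int_{D_\theta}\bar w^{-b}h(\theta,w)\psi(\sigma)\,dA\,d\theta .
\]

\begin{lemma}\label{L:J}
$|J|\lesssim1+\Gamma T^{20k}$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:ray}, $J$ is a constant multiple of
\[
\int_{-\beta}^{\beta}\rho(\theta)e^{ib\theta}\int_{\varepsilon_2}^{2\varepsilon_1}\psi^{(b-1)}(r)(1-r)^{b-1}h^\flat(r,\theta)\,dr\,d\theta .
\]
We have $|\psi^{(b-1)}(r)|\lesssim r^b$. By Lemma \ref{L:point}, the ranges $\varepsilon_2\le r\le2\varepsilon_2$ and $\varepsilon_1\le r\le2\varepsilon_1$ contribute at most a constant times
\begin{equation}\label{E:ends}
\varepsilon_2^{1/2}\|H\|+\Gamma\varepsilon_1^{-k}.
\end{equation}

On $[2\varepsilon_2,\varepsilon_1]$ the function $\psi^{(b-1)}$ is a constant multiple of $r^b$. Expanding $(1-r)^{b-1}$, we see that the rest of $J$ is a linear combination of the integrals
\[
\int_{-\beta}^{\beta}\rho(\theta)e^{-il\theta}\,\Phi_l(\theta)\,d\theta,\qquad1\le l\le b,
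\]
where $\Phi_l(\theta)$ is the integral of $w^{b+l-1}h^\flat\,dw$ along the segment $w=re^{i\theta}$, $2\varepsilon_2\le r\le\varepsilon_1$. By Cauchy's theorem in the variable $\log r+i\theta$, the difference $\Phi_l(\theta)-\Phi_l(0)$ is an integral over two arcs. These have radii $2\varepsilon_2$ and $\varepsilon_1$, and their angles $\theta'$ lie between $0$ and $\theta$. On them $\rho(\theta')\geq\rho(\theta)$. Lemma \ref{L:point} therefore bounds $\rho(\theta)|\Phi_l(\theta)-\Phi_l(0)|$ by a constant times \eqref{E:ends}.

The same lemma gives $|\Phi_l(0)|\lesssim\|H\|\int_0^1r^{-1/2}dr$. By \eqref{E:rho}, the contribution of $\Phi_l(0)$ is $\lesssim T^{-a}\|H\|$. The claim follows from \eqref{E:Hnorm}.
\end{proof}

\subsection{Proof of Proposition \ref{P:loss}}

On $\Omega$ there is a holomorphic branch of $\log w$ with $|\arg w-\theta|<\pi/2$, and so with $|\arg w|<8$. Using this branch, define
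\[
g=w^{-b}\exp\bigl(-(\varepsilon_3/w)^{1/10}\bigr),\qquad G=T^{-10a}z^{-1}\zeta_1^j\,g .
\]
Since $\re(\varepsilon_3/w)^{1/10}\geq\frac12(\varepsilon_3/|w|)^{1/10}$,
\begin{equation}\label{E:g}
|g|\lesssim\min(|w|^{-b},\varepsilon_3^{-b}),\qquad|w^bg-1|\le(\varepsilon_3/|w|)^{1/10}.
\end{equation}
In particular $G\in A^2(\Omega)$. By \eqref{E:q} with $r=T^{-42k}$,
\begin{equation}\label{E:Gp}
|G(p)|\gtrsim r^{a/2-b}=T^{21k}.
\end{equation}

We now bound $G(p)$ from above. Let $f=\kappa(\sigma/\varepsilon_1-1)G$. On the support of $f$ we have $|w|\geq\varepsilon_1/2$. So $f\in C^\infty(\Ob)$, and
\begin{equation}\label{E:f}
|Bf(p)|\le\Gamma\|f\|_{C^{k-2n}}\lesssim\Gamma\,T^{-10a}\varepsilon_1^{-b-k+2n}\lesssim\Gamma T^{20k}.
\end{equation}
The function $G-f$ transforms like $z^{-1}\zeta_1^j$ under the rotations. Hence
\[
G(p)-Bf(p)=(G-f,K(\cdot,p))=(G-f,H)=c_{j,d}\,\overline{J'},
\]
where
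\[
J'=\int_{-\pi-3}^{\pi+3}\int_{D_\theta}\bar g\,h\,\bigl(1-\kappa(\sigma/\varepsilon_1-1)\bigr)W(\theta,\sigma)\,dA\,d\theta .
\]
We claim that
\begin{equation}\label{E:JJ}
|J'-J|\lesssim T^{-a/2}\|H\|.
\end{equation}
From \eqref{E:W}, \eqref{E:g}, and $\sigma\le2|w|$ we obtain
\begin{equation}\label{E:gW}
|g|^2W\lesssim\bigl(|w|^{-2b}\sigma^a+\varepsilon_3^{-2b}\tau^a\bigr)\rho\lesssim|w|^{-1}\rho .
\end{equation}
We split $J'$ into three parts, and use \eqref{E:norm} and the Cauchy--Schwarz inequality on each.

The first part is the integral over $|\theta|>\beta$. By \eqref{E:gW} and \eqref{E:rho}, it is $\lesssim T^{-a/2}\|H\|$. For $|\theta|\le\beta$ write
\[
1-\kappa(\sigma/\varepsilon_1-1)=\bigl(1-\kappa(\sigma/\varepsilon_2-1)\bigr)+\sigma^{-a}\psi(\sigma).
\]
The first summand is supported in $\{\sigma\le2\varepsilon_2\}$, which has area $2\pi\varepsilon_2$ in $D_\theta$. By H\"older's inequality, the integral of $|w|^{-1}$ over this set is $\lesssim\varepsilon_2^{1/3}=T^{-a}$. So the second part is also $\lesssim T^{-a/2}\|H\|$.

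On the support of $\psi(\sigma)$ we have $\varepsilon_2\le\sigma\le2\varepsilon_1$ and $|w|\geq\varepsilon_2/2$. There \eqref{E:W} and \eqref{E:g} give
\[
|\bar g\,W-\bar w^{-b}\sigma^a\rho|\lesssim T^{-a}|g|\,W .
\]
By \eqref{E:gW}, the third part differs from $J$ by at most a constant times $T^{-a}\|H\|$. This proves \eqref{E:JJ}.

Combining \eqref{E:Gp}, \eqref{E:f}, \eqref{E:JJ}, \eqref{E:Hnorm}, and Lemma \ref{L:J}, we get
\[
T^{21k}\lesssim|G(p)|\lesssim1+\Gamma T^{20k}.
\]
Thus $T\lesssim1+\Gamma$, which is the assertion of Proposition \ref{P:loss}.\qed

\section{Proof of Theorem \ref{T:conj}}\label{S:conj}

We need the following inequality from \cite[Section 5]{HMS}. Its proof there uses no regularity of $B$. On any smoothly bounded domain, and for every $s\in\mathbb N$,
\begin{equation}\label{E:HMS}
|(f,H)|\le C_s\|f\|\,\|H\|_{-s}\qquad\text{whenever }\bar f,H\in A^2(\Omega).
\end{equation}
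Here $\|\cdot\|_{-s}$ is the norm in the dual of the Sobolev space $H_0^s(\Omega)$.

\begin{proof}[Proof of Theorem \ref{T:conj}]
Let $\bar f\in A^2(\Omega)$. Then $E_\nu f=0$ for $\nu>0$. So for $H\in A^2(\Omega)$,
\[
|(Bf,H)|=|(f,E_0H)|\le\|f\|\,\|H\|_{1/\mu}.
\]
Proposition \ref{P:duality} gives $\|Bf\|_\mu\le2\|f\|$, and hence $V_3^sBf\in L^2(\Omega)$ for all $s$.

Let $V$ be $V_1$ or $V_2$, and let $\Pi_l$, $l\in\mathbb Z$, be the Fourier projections of the corresponding rotation. For $l\neq0$ we have $\Pi_lH=l^{-s}V^s\Pi_lH$, so that $\|\Pi_lH\|_{-s}\le C_s|l|^{-s}\|H\|$. By \eqref{E:HMS},
\[
|(\Pi_lBf,H)|=|(f,\Pi_lH)|\le C_s|l|^{-s}\|f\|\,\|H\|.
\]
Thus $\|\Pi_lBf\|$ decays faster than every power of $|l|$, and $V^sBf\in L^2(\Omega)$ for all $s$. Lemma \ref{L:smooth} completes the proof.
\end{proof}

\begin{remark}
On $\Omega$ the growth restriction of Bell and Boas fails already in the supremum norm. Indeed, by \cite{Be}, for each $N$ every $f\in C^\infty(\Ob)$ has the same projection as a smooth function that vanishes to order $N$ on $b\Omega$. A bound $\sup_p|K(p,q)|\le C\delta(q)^{-N}$ would therefore contradict Theorem \ref{T:main}(iii).
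\end{remark}

\end{document}
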